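# The cone conjecture for mod $p$ automorphic forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the cone conjecture of Goldring and Koskivirta for all Shimura varieties of Hodge type, at every prime of hyperspecial level. Up to saturation, the weights of nonzero mod $p$ automorphic forms are exactly the weights that occur on the stack of $G$-zips. The main tool is an approximation theorem for families of displays over complete curves. We also show that the abstract form of the conjecture, for schemes carrying only a $G$-zip, is false.

## 1. Introduction

Let $k=\overline{\mathbb F}_p$. A Shimura variety of Hodge type with hyperspecial level at $p$ determines a reductive group $G$, a minuscule cocharacter $\mu$, and the stack $\mathcal X=G\text{-}\mathsf{Zip}^\mu$ of Pink–Wedhorn–Ziegler [PWZ]. This stack is a group-theoretic version of the stack of truncated Barsotti–Tate groups of level one. It has finitely many points, and its zeta function is computed in [LZ]. The special fibre of the Shimura variety maps smoothly to $\mathcal X$ [Zh]. A basic question is how much of its global geometry $\mathcal X$ controls.

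Each character $\lambda$ of a maximal torus defines an automorphic vector bundle $\mathcal V(\lambda)$ on $\mathcal X$. For $Y\to\mathcal X$ put
$$C(Y)=\{\lambda : H^0(Y,\mathcal V(n\lambda))\ne0\text{ for some }n\ge1\}.$$
The **cone conjecture** ([GK1]; [GK3, Conjecture 1]) asserts that the cone of the special fibre equals $C(\mathcal X)$. The latter has a purely representation-theoretic description [IK1].

**Previous results.** The conjecture was known in the following cases.

- Hilbert modular varieties, by Diamond–Kassaei [DK] and Goldring–Koskivirta [GK1].
- Groups of type $A_1^n$, $C_2$ and split $A_2$ [GK1].
- $\mathrm{GSp}_6$ for $p\ge5$, and $\mathrm{GU}(r,s)$ for $r+s\le4$, except $\mathrm{GU}(2,2)$ at inert primes [GK3].
- Siegel modular varieties of every genus, by Koskivirta [Ko].

The general case is still stated as a conjecture in [Or, Conjecture 2.8.1].

**New results.** Let $N$ be the order of the finite automorphism group scheme of the open point of $\mathcal X$.

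**Theorem A.** *Consider a Shimura variety of Hodge type with hyperspecial level at $p$. Let $X$ be the geometric special fibre of a smooth projective toroidal compactification of its integral canonical model. Then*
$$H^0(X,\mathcal V(\lambda))\neq0\quad\Longrightarrow\quad H^0(\mathcal X,\mathcal V(N\lambda))\ne0 .$$
*Moreover $C(X)=C(\mathcal X)$.*

There is no restriction on $p$, and the ordinary locus may be empty. When the boundary of the minimal compactification has codimension at least two, Koecher's principle [LS, Theorem 2.5.11] gives the same statement for the open Shimura variety.

Theorem A turns results about $C(\mathcal X)$ into vanishing theorems for automorphic forms. In particular it proves the explicit inequalities of [GK4, Conjecture 2]. It also shows that the weight cone is spanned by partial Hasse invariants exactly in the cases classified in [IK2]. Corollary 5.3 gives the answer for scalar weights.

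We deduce Theorem A from a more general statement. The terms are defined in §2.

**Theorem B.** *Let $\mu$ be minuscule, and let $X$ be a proper integral $k$-scheme of dimension $d=\dim G/P$ with a morphism $\zeta:X\to\mathcal X$. Assume:*

1. *over the perfection of $X$, the zip $\zeta$ comes from a $(G,\mu)$-display;*
2. *some Hasse invariant pulls back to a nonzero section whose divisor $D_X$ is semiample and big.*

*Let $\mathcal V$ be the bundle attached to a representation of $P$. If $H^0(X,\mathcal V)\ne0$, then $H^0(\mathcal X,\mathrm{Sym}^N\mathcal V)\neq0$. Both conclusions of Theorem A hold for $X$.*

Goldring and Koskivirta also stated an abstract conjecture that involves only the zip [GK1, Conjecture 2.1.6]. For data of Hodge type, it predicts $C(X)=C(\mathcal X)$ under two hypotheses. Each connected component of $X$ should map smoothly onto $\mathcal X$, and all global functions on closed flag strata should be locally constant.

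**Theorem C.** *For every $p$, the abstract conjecture fails for $G=\mathrm{Res}_{\mathbb F_{p^2}/\mathbb F_p}\mathrm{GL}_3$ with signatures $(1,2),(2,1)$.*

So Theorem A cannot be deduced from the hypotheses of the abstract conjecture.

**Method.** In the Siegel case, Koskivirta tests forms on Hilbert modular subvarieties and takes norms [Ko]. Suitable subvarieties need not exist in general, so we construct test curves directly.

Given a generically $\mu$-ordinary display on a complete curve $\Gamma$, we show that $d$ Witt coordinates control the growth of the generic isomorphism between the displays on $X$ and $\Gamma$. Fixing these coordinates cuts out a curve in a cover of the $(d+1)$-dimensional variety $X\times\Gamma$. Along this curve the two zips agree up to an arbitrarily small error. We apply this to the transversal curves of Imai–Koskivirta [IK1, §3], and a homogeneity argument removes the error. The growth conditions on Witt vectors are those of the theory of overconvergent $F$-crystals, as in [dJ].

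## 2. Zips and displays

Let $G$ be a connected reductive group over $\mathbb Z_p$. The same letter denotes its base changes. Fix a closed embedding $G\subset\mathrm{SL}_m$ and a Borel pair $T\subset B$ over $\mathbb Z_p$. As in [GK1], the roots of $B$ are negative. Let $\Delta$ be the set of simple roots.

Write $\varphi$ for Frobenius on points, and $\sigma$ for the Galois action on the root datum. Over $k$ we have $\varphi(U_\beta)=U_{\sigma\beta}$, and $\varphi\circ\xi=p\,\sigma\xi$ for a cocharacter $\xi$.

Let $\mu$ be dominant and minuscule. Let $L$ be its centralizer and $I\subset\Delta$ the set of simple roots of $L$. Let $U^\pm$ be the unipotent groups with roots $\langle\beta,\mu\rangle=\pm1$. Put $P=LU^-$, so that $d=\dim U^-$. Over $k$ put $Q=\varphi(LU^+)$ and
$$E=\{(ul,\ u'\varphi(l)) : u\in U^-,\ u'\in\varphi(U^+),\ l\in L\}\subset P\times Q .$$
This group acts on $G$ by $(x,y)\cdot g=xgy^{-1}$, and $\mathcal X=[E\backslash G]$.

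A representation $V$ of $P$ is a representation of $E$ through the first projection. It defines a bundle $\mathcal V$ on $\mathcal X$ whose sections are the $E$-equivariant maps $G\to V$. The bundle $\mathcal V(\lambda)$ comes from $V(\lambda)=\mathrm{Ind}_B^P\lambda$.

Let $L_0$ be the standard Levi subgroup with simple roots $I_0=\bigcap_i\sigma^iI$. We use two standard facts ([KW, Lemma 3.2.1]; [IK1, §3]).

- **(Z1)** The orbit $\Omega=E\cdot1$ is open and dense. The stabilizer $S$ of $1$ is finite, and $S(k)=\{(l,l):l\in L_0(\mathbb F_p)\}$. Thus $N$ is the order of $S$.
- **(Z2)** The complement $G\setminus\Omega$ is the union of the closures of the codimension-one orbits $E\cdot\dot s_\alpha$, for $\alpha\in\Delta\setminus I$. Here $\dot s_\alpha$ is any representative of the reflection in $\alpha$.

A *Hasse invariant* is a function $\mathrm{Ha}$ on $G_k$ with nonvanishing locus $\Omega$, such that $\mathrm{Ha}(e\cdot g)=\chi(e)\mathrm{Ha}(g)$ for a character $\chi$ of $E$. We fix the one in Theorem B.

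For a perfect $k$-algebra $R$, let a bar denote reduction modulo $p$, and put
$$H(R)=\{x\in G(W(R)):\bar x\in P(R)\},\qquad \Phi(x)=\varphi\big(\mu(p)^{-1}x\mu(p)\big).$$
Then $\Phi:H(R)\to G(W(R))$ is a homomorphism. The map
$$x\mapsto\langle x\rangle=(\bar x,\overline{\Phi(x)})$$
is a surjective homomorphism $H(R)\to E(R)$.

Let $H$ act on $G(W(\cdot))$ by $x\cdot g=xg\Phi(x)^{-1}$. A *$(G,\mu)$-display* on a perfect scheme is an object of the étale quotient stack, as in [BP]. Reduction modulo $p$ sends a display to a zip.

Let $G_i(R)\subset G(W(R))$ denote the kernel of reduction modulo $p^i$.

**Lemma 2.1.** *Let $R$ be a normal $k$-domain with algebraically closed fraction field $K$. Let $g\in G(W(R))$ with $\bar g\in\Omega(R)$. Every $e\in E(K)$ with $e\cdot1=\bar g$ lifts to some $\tau\in H(K)$ with $\tau\cdot1=g$. Every such $\tau$ lies in $H(R)$.*

*Proof.* For $i\geq1$ put $H_i=G_i\cap\Phi^{-1}(G_i)$. Then $H/H_1=E$. The group $H_i$ consists of the products $u^-lu^+$ with $u^-,l\equiv1 \pmod{p^i}$ and $u^+\equiv1\pmod{p^{i+1}}$. So both $H_i/H_{i+1}$ and $G_i/G_{i+1}$ identify with $\mathfrak g=\mathrm{Lie}\,G_k$. In terms of the $\mu$-grading, the map $x\mapsto x\cdot1$ induces the additive map
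$$\psi:\mathfrak g\to\mathfrak g,\qquad a_-+a_0+a_+\mapsto a_-+a_0-\varphi(a_0+a_+).$$

This map preserves the sum of the negative root spaces. There it is $a\mapsto a-\varphi(a_0)$, which is étale. It also preserves the complementary Borel subalgebra. There it is $a\mapsto a_0-\varphi(a)$, which is finite. Hence $\psi$ has finite kernel and is an isogeny.

Thus $\psi$ and the orbit map $E\to\Omega$ are finite and surjective. Under such a map every $R$-point lifts to a $K$-point, and every lift is an $R$-point. Successive approximation along the $H_i$ gives both assertions. ∎

For a proper integral $k$-scheme $Y$, let $Y^+$ be its normalization in an algebraic closure of $k(Y)$.

**Definition 2.2.** A *framed display* on $Y^+$ consists of a finite cover by nonempty affine opens $\operatorname{Spec}R_a$ and the following data.

- Elements $g_a\in G(W(R_a))$ such that the functions $h_a=\mathrm{Ha}(\bar g_a)$ are local equations for the pullback of a semiample effective Cartier divisor $D_Y$ on $Y$.
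- Elements $\tau_a\in H(R_a[1/h_a])$ such that $\tau_a\cdot1=g_a$ and $c_{ab}:=\tau_a\tau_b^{-1}\in H(R_{ab})$. Here $R_{ab}$ is the ring of the overlap.

We write $Y^\circ\subset Y^+$ for the complement of $D_Y$.

The scheme $X$ of Theorem B has a framed display. Indeed, the local rings of $X^+$ are strictly henselian, so its display is given by elements $g_a$ and transitions $c_{ab}$ on a Zariski cover. By Lemma 2.1 we can choose one $\tau_a$ at the generic point and put $\tau_b=c_{ba}\tau_a$. The same lemma shows that $\tau_b\in H(R_b[1/h_b])$.

## 3. An overconvergent frame

Let $R$ be a perfect $k$-domain and $0\ne h\in R$. Define subrings of $W(R[1/h])$ by
$$W^h(R)=\Big\{\sum p^i[x_i]:x_i\in h^{-i}R\Big\},$$
$$W^\dagger(R)=\Big\{\sum p^i[x_i]:\text{ for some integer }C,\ x_i\in h^{-C(i+1)}R\text{ for all }i\Big\}.$$
To see that $W^h$ is a ring, note that its elements are those lying in $[h]^{-i}W(R)$ modulo $p^{i+1}$ for every $i$. Also $W^\dagger=\bigcup_nW^{h^n}[[h]^{-1}]$.

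The ring $W^h$ is complete for the nonzerodivisor $\pi=p/[h]$, and $W^h/\pi=R$. The ring $W^\dagger$ is stable under $\varphi$ and satisfies
$$W^\dagger/p^2=W_2(R[1/h]),\qquad W^\dagger[1/p]\cap W(R[1/h])=W^\dagger .$$

The ideal $p^2W^\dagger$ is the increasing union of the ideals $(p/[h^n])^2W^{h^n}$, and $W^{h^n}$ is complete for the $n$-th of these. Being a henselian pair depends only on the ideal as a nonunital ring [St, Tag 09XI]. So $(W^\dagger,p^2W^\dagger)$ is henselian. Since $G$ is smooth, the map
$$G(W^\dagger(R))\to G(W_2(R[1/h]))\quad\text{is surjective.}\tag{1}$$

**Proposition 3.1.** *For a framed display on $Y^+$ there exists $\tau_Y\in G_2(\mathcal O(Y^\circ))$ such that, for every $a$, the elements*
$$\gamma_a=\tau_a\tau_Y^{-1}\qquad\text{and}\qquad g_Y=\tau_Y\cdot1$$
*lie in $G(W^\dagger(R_a))$, formed with $h=h_a$. Moreover $g_Y\equiv1\pmod p$.*

*Proof.* By (1), choose $\gamma'_a\in G(W^\dagger(R_a))$ congruent to $\tau_a$ modulo $p^2$. The cocycle
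$$\kappa_{ab}=(\gamma'_a)^{-1}c_{ab}\gamma'_b$$
has entries in $W^\dagger(R_{ab})$ and is trivial modulo $p^2$. So for some $n\geq 1$ it takes values in $\mathcal K_2$, where
$$\mathcal K_i=\ker\big(G(W^{h^n})\to G(W^{h^n}/(p/[h^n])^i)\big).$$
These groups do not depend on the local equation $h$ of $D_Y$. On our affine opens the filtration $(\mathcal K_i)$ is complete. By smoothness of $G$, its graded pieces are the sections of $\mathfrak g\otimes\mathcal O(inD_Y)$.

Bhatt's theorem [Bh, Proposition 7.2] says that the higher cohomology of a semiample line bundle on a proper variety in characteristic $p$ is killed by a finite surjective cover. Passing to the limit gives
$$H^1(Y^+,\mathcal O(inD_Y))=0 .$$
Our affine cover computes this group. We can therefore trivialize $\kappa$ on one graded piece after another. In the limit, $\kappa_{ab}=\kappa_a\kappa_b^{-1}$ with $\kappa_a\in\mathcal K_2(R_a)$.

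Put $\gamma_a=\gamma_a'\kappa_a$. The elements $\gamma_a^{-1}\tau_a$ agree on overlaps and define $\tau_Y$. Finally, $g_Y=\gamma_a^{-1}g_a\Phi(\gamma_a)$ has entries in $W^\dagger[1/p]\cap W=W^\dagger$. It is trivial modulo $p$ because $\Phi(G_2)\subset G_1$. ∎

## 4. The approximation theorem

### An estimate

Let $K\supset k$ be algebraically closed, with a nonarchimedean absolute value and valuation ring $O$. Write $\log^+=\max(\log,0)$. For $x=\sum p^j[x_j]\in W(K)$ put
$$\ell_i(x)=\max_{j\le i}\log^+|x_j| .$$
For a matrix, take the maximum over its entries. Then
$$\ell_i(x+y)\le\max(\ell_i(x),\ell_i(y)),\qquad \ell_i(xy)\le\max_{j+j'=i}\big(\ell_j(x)+\ell_{j'}(y)\big),$$
$$\ell_i(\varphi x)=p\,\ell_i(x),\qquad \ell_{i+1}(px)=\ell_i(x).$$
For $x\in G_1(K)$ or $x\in pW(K)$, define
$$\|x\|_n=\max_{1\le i\le n}\ell_i(x)/i .$$

For $0\neq h\in O$, we have $\|x\|_n\le-\log|h|$ exactly when $x$ modulo $p^{n+1}$ is defined over the subring $A=W^h(O)/\pi^{n+1}$ of $W_{n+1}(K)$. This has two consequences for $x,y\in G_1(K)$.

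- $\|x^{-1}\|_n=\|x\|_n$ and $\|xy\|_n\le\max(\|x\|_n,\|y\|_n)$.
- If $x=u^-lu^+$, then $\|x\|_n$ is the maximum of $\|l\|_n$ and the norms of the root coordinates of $u^\pm$.

For the second, note that $U^-\times L\times U^+\to G$ is an open immersion. Its image contains every $A$-point that is trivial modulo the nilpotent element $\pi$.

For any perfect $R$ and $e=u^-lu^+\in G_1(R)$, let $F_n(e)\in R^d$ consist of the coefficients of $p^n$ in the Teichmüller expansions of the $d$ root coordinates of $u^-$.

**Lemma 4.1.** *Let $g,g'\in G_1(K)$ and $e\in G_2(K)$ satisfy $e\cdot g=g'$. If $n\ge3$ and $F_n(e)\in O^d$, then*
$$\|e\|_n\le\max(\|g\|_n,\|g'\|_n).$$

*Proof.* Write $e=u^-lu^+$. Passing to $\mu(p)^{-1}e\mu(p)$ fixes $l$. It divides the coordinates of $u^+$ by $p$, which does not decrease their norms. It multiplies each coordinate $u$ of $u^-$ by $p$.

By hypothesis $\ell_1(u)=0$ and $\ell_n(u)=\ell_{n-1}(u)$. Therefore
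$$\|pu\|_n=\max_{2\le i\le n-1}\frac{\ell_i(u)}{i+1}\ge\frac23\|u\|_n .$$
It follows that $\|\Phi(e)\|_n\ge\frac{2p}3\|e\|_n$. Since $\Phi(e)=(g')^{-1}eg$, we obtain
$$\tfrac43\|e\|_n\le\max(\|e\|_n,\|g\|_n,\|g'\|_n),$$
which proves the lemma. ∎

### Constructing curves

Let $X$ be as in Theorem B, with its framed display and charts indexed by $a$. Call a point of $X^\circ(k)$ *general* if its image lies on no complete curve in $X\setminus D_X$. A multiple of $D_X$ defines a generically finite morphism that contracts all such curves. So all points in some dense open subset are general.

**Theorem 4.2.** *Let $\Gamma$ be a smooth proper connected curve with a framed display on $\Gamma^+$, with charts indexed by $b$. Let $x_0\in X^\circ(k)$ be general, let $y_0\in\Gamma^\circ(k)$, and let $\epsilon>0$. There is a $k$-morphism $\theta:\Gamma^\circ\to X^\circ$ with $\theta(y_0)=x_0$ and the following property.*

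*Take any absolute value on $\overline{k(\Gamma)}$. Choose charts $b$ and $a$ containing its centres on $\Gamma^+$ and, through $\theta$, on $X^+$. Then all entries of $\bar\tau_b\cdot\theta^*\bar\tau_a^{-1}$ have absolute value at most $|h_b|^{-\epsilon}$.*

*Proof.* Apply Proposition 3.1 to $X$ and to $\Gamma$, and put
$$e=\tau_\Gamma\tau_X^{-1}\in G_2\big(\mathcal O(X^\circ)\otimes_k\mathcal O(\Gamma^\circ)\big).$$
Then $e\cdot g_X=g_\Gamma$. Fix $r\ge1$ such that $p^r\mathrm{Ad}(\varphi(\mu(p)))$ preserves $M_m(W(k))$. Let $n=rj$, with $j$ large. The constants $C,C'$ below depend only on the data already fixed, and not on $j$.

*Step 1: the curve.* The $d$ functions $F_n(e)$ are defined on $X'\times\Gamma'$, for some finite normal covers $X'$ of $X\setminus D_X$ and $\Gamma'$ of $\Gamma\setminus D_\Gamma$. This product has dimension $d+1$. Hence the locus
$$F_n(e)=F_n(e)(x_0,y_0)\tag{2}$$
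contains a closed integral curve $Z$ through the image of $(x_0,y_0)$. By going-down, $Z$ is the image of a closed integral subscheme $Z^+\subset X^\circ\times\Gamma^\circ$ through $(x_0,y_0)$.

*Step 2: linear growth.* Take any absolute value on $K=\overline{k(Z^+)}$. By properness it gives $O$-points of charts $a$ and $b$. We pull everything back to $K$. Put
$$s_X=-\log|h_a|,\qquad s_\Gamma=-\log|h_b|,\qquad s=s_X+s_\Gamma .$$
Proposition 3.1 gives a constant $C$ such that
$$\ell_i(\gamma_a^{-1}),\ \ell_i(\gamma_b)\le C(i+1)s,\qquad \|g_X\|_n,\ \|g_\Gamma\|_n\le Cs .$$
By (2) we have $F_n(e)\in k^d\subset O^d$. So Lemma 4.1 gives $\|e\|_n\le Cs$. The element $e'=\tau_b\tau_a^{-1}=\gamma_be\gamma_a^{-1}$ therefore satisfies
$$\ell_n(e')\le C(n+2)s.\tag{3}$$

*Step 3: a pole modulo $p$ forces exponential growth.* We have $\Phi(e')=g_b^{-1}e'g_a$ with $g_a,g_b\in G(W(O))$. Hence $\ell_i(\Phi(e'))=\ell_i(e')$ for all $i$. By the choice of $r$,
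$$p\,\ell_i(e')=\ell_i(\varphi e')\le\ell_{i+r}(\Phi(e'))=\ell_{i+r}(e').$$
Iterating $j$ times and using (3), we get
$$\ell_0(\Phi(e'))=\ell_0(e')\le\epsilon_js,\qquad \epsilon_j=C(rj+2)p^{-j}.\tag{4}$$

Now $h_b=\chi(\langle e'\rangle)h_a$, and $\chi^{\pm1}$ are polynomials in the matrix entries. So (4) gives $|s_X-s_\Gamma|\le C'\epsilon_js$. Choose $j$ so large that $C'\epsilon_j\le\frac12$ and $4\epsilon_j\le\epsilon$. Then, for every absolute value,
$$s_X\le3s_\Gamma,\qquad \ell_0(e')\le\epsilon s_\Gamma.\tag{5}$$

*Step 4: the curve is a graph.* By (5), a valuation centred in $\Gamma^\circ$ is also centred in $X^\circ$. Hence $Z\to\Gamma'$ is proper. If it were constant, $Z$ would be a complete curve in $X'$ through the image of $x_0$. This is excluded because $x_0$ is general.

So $Z\to\Gamma'$ is finite and surjective, and $Z^+\to\Gamma^\circ$ is integral and dominant. Since $\Gamma^\circ$ is normal with algebraically closed function field, this map is an isomorphism. Thus $Z^+$ is the graph of a morphism $\theta$, and (5) is the required estimate. ∎

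## 5. Proof of Theorem B

### Homogeneous test curves

For $\alpha\in\Delta\setminus I$, let $r_\alpha\ge1$ be minimal with $\sigma^{-r_\alpha}\alpha\notin I$. The chains $\{\sigma^{-i}\alpha:0\le i<r_\alpha\}$ partition $\Delta\setminus I_0$. So we can choose a single $\eta\in X_*(T)_{\mathbb Q}$, orthogonal to $I_0$, with
$$\langle\sigma^{-i}\alpha,\eta\rangle=p^{-i}\qquad(\alpha\in\Delta\setminus I,\ 0\le i<r_\alpha).$$
In particular $\eta$ is central in $L_0$. As in [IK1], put
$$\delta_\alpha=(1-p\sigma)^{-1}\alpha^\vee=-\sum_{i\ge1}p^{-i}\sigma^{-i}\alpha^\vee .$$
Set $c_\alpha=1-\langle\alpha,\delta_\alpha\rangle$. Simple roots in one $\sigma$-orbit have the same length. So $\langle\alpha,\sigma^{-i}\alpha^\vee\rangle\ge-1$ for all $i$, and this number equals $2$ for some $i\geq1$. Hence $c_\alpha>0$.

Choose compatible rational powers of $t$ in $\overline{k(t)}$. Let $n_\alpha(t)$ be the image of $\left(\begin{smallmatrix}t&-1\\1&0\end{smallmatrix}\right)$ under the root homomorphism $\mathrm{SL}_2\to G$ of $\alpha$. Then $n_\alpha(0)$ represents the reflection in $\alpha$.

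**Lemma 5.1.** *There is $e_\alpha(t)\in E(k[t^{\mathbb Q}])$ with $e_\alpha(t)\cdot1=n_\alpha(t)$ whose first component has the form*
$$a_\alpha(t)=\delta_\alpha(t)\,\eta(t^{c_\alpha})\,m_\alpha\,\eta(t^{-c_\alpha}),\qquad m_\alpha\in P(k).$$

*Proof.* Write $r,c,\delta$ for $r_\alpha,c_\alpha,\delta_\alpha$. Parametrize the root groups of $\sigma^{-i}\alpha$ by maps $x_i$, with $x_0=x_\alpha$ and $\varphi(x_i(z))=x_{i-1}(z^p)$. Put
$$u(z)=x_1(z^{1/p})\cdots x_{r-1}(z^{1/p^{r-1}})\in L .$$
Then
$$x_0(z)u(z)=\varphi(u(z))\,x_{r-1}(z^{1/p^{r-1}}),$$
and the last factor lies in $\varphi(U^+)$. So $(u(z),x_0(z)u(z))$ belongs to $E$. It sends $1$ to $x_\alpha(-z)$.

Take $z=t^c$. Since $\varphi(\delta(t))=\delta(t)\alpha^\vee(t)^{-1}$, acting by $(\delta(t),\varphi(\delta(t)))$ gives $x_\alpha(-t)\alpha^\vee(t)$. Acting next by $(x_{-\alpha}(t^{-1}),1)$ gives $n_\alpha(t)$.

The first component of the product of these three elements is
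$$x_{-\alpha}(t^{-1})\,\delta(t)\,u(t^c)=\delta(t)\,x_{-\alpha}(t^{-c})\,u(t^c).$$
By the choice of $\eta$, it has the stated form with $m_\alpha=x_{-\alpha}(1)u(1)$. ∎

### A regular vector

**Proposition 5.2.** *Suppose $H^0(X,\mathcal V)\ne0$. There is a nonzero $v\in V$ such that $a_\alpha(t)\,l\,v$ involves no negative power of $t$, for all $\alpha\in\Delta\setminus I$ and $l\in L_0(\mathbb F_p)$.*

*Proof.* A nonzero section gives elements $f_a\in V\otimes R_a$ with $f_a=\bar c_{aa'}f_{a'}$. The elements $\bar\tau_a^{-1}f_a$ glue to a nonzero map $f:X^\circ\to V$.

Write $f=\sum_{j\in\mathbb Q}f^{(j)}$ according to the $\eta$-grading of $V$. Let $j_0$ be minimal with $f^{(j_0)}\neq0$. Choose a general $x_0$ with
$$v:=f^{(j_0)}(x_0)\ne0 .$$
We show that this $v$ works. Fix $\alpha$ and $l$, and write $c=c_\alpha$.

Let $\Gamma=\mathbb P^1$, with coordinate $t$. Cover $\Gamma^+$ by the spectra of the integral closures $R_0$ of $k[t]$ and $R_\infty$ of $k[t^{-1}]$. Lift $n_\alpha(t)$ to $g_0\in G(W(R_0))$. By Lemma 5.1 and (Z2), $h_0$ is a nonzero constant times a positive power of $t$. Lemma 2.1 gives $\tau_0\in H(R_0[1/t])$ with
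$$\tau_0\cdot1=g_0,\qquad\langle\tau_0\rangle=e_\alpha(t)\,(l,l).$$
Put $g_\infty=\tau_\infty=1$. This is a framed display with $\Gamma^\circ=\operatorname{Spec}R_\infty$. Let $y_0$ lie over $t=\infty$.

Suppose that $a_\alpha(t)lv$ involves a negative power of $t$. The element $l$ preserves the $\eta$-grading. So by Lemma 5.1 there are a $T$-weight $\nu$ and a linear form $\xi$ on $V$, factoring through the weight space $V_\nu$, such that
$$\xi(m_\alpha lv)\ne0,\qquad \kappa:=\langle\nu,\delta_\alpha+c\eta\rangle-cj_0<0 .$$
Take $\theta$ from Theorem 4.2. Then $\xi(a_\alpha(t)\,l\,\theta^*f)=t^\kappa\Psi$, where
$$\Psi=\sum_{j\ge j_0}t^{-c(j-j_0)}\,\xi\big(m_\alpha l\,\theta^*f^{(j)}\big).$$
Since $c>0$, we have $\Psi\in R_\infty$ and $\Psi(y_0)=\xi(m_\alpha lv)\ne0$.

Now take any absolute value with $|t|<1$, and a chart $a$ as in Theorem 4.2. Then
$$a_\alpha(t)\,l\,\theta^*f=(\bar\tau_0\cdot\theta^*\bar\tau_a^{-1})\,\theta^*f_a ,$$
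and $\theta^*f_a$ is integral. The matrix coefficients of $V$ are fixed polynomials in the entries of $P\subset\mathrm{SL}_m$. Theorem 4.2 therefore gives $|t^\kappa\Psi|\le|t|^{-C\epsilon}$, with $C$ independent of $\epsilon$ and of the absolute value.

Choose $\epsilon$ with $C\epsilon<-\kappa$. Then $|\Psi|<1$ at every place over $t=0$. The algebraic function $\Psi$ thus has no poles and has a zero, so $\Psi=0$. This contradicts $\Psi(y_0)\ne0$. ∎

### Taking the norm

Let $q$ be the order of the identity component $S^0$, a power of $p$. Then $N=q\,|L_0(\mathbb F_p)|$. With $v$ as in Proposition 5.2, put
$$w=\prod_{l\in L_0(\mathbb F_p)}(lv)^q\in\mathrm{Sym}^NV .$$
This vector is nonzero and is fixed by $S(k)$. Every element of the augmentation ideal of $S^0$ has $q$-th power zero, so $S^0$ fixes $w$ too. Hence $e\cdot1\mapsto ew$ defines an $E$-equivariant map
$$\Omega=E/S\to\mathrm{Sym}^NV .$$

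Suppose this map has a pole along the divisor $E\cdot\dot s_\alpha$. By equivariance, its leading polar term is nonzero at every point of this orbit. Its restriction to the curve $n_\alpha(t)$ then has a pole at $t=0$. But this restriction is $\prod_l(a_\alpha(t)lv)^q$, which has no pole.

By (Z2) and normality, the map extends to $G$. This proves $H^0(\mathcal X,\mathrm{Sym}^N\mathcal V)\ne0$.

For $V=V(\lambda)$, compose with the multiplication map $\mathrm{Sym}^NV(\lambda)\to V(N\lambda)$. The image of $w$ is a product of nonzero functions on the irreducible variety $P$, so it is nonzero. Thus $H^0(\mathcal X,\mathcal V(N\lambda))\ne0$, and $C(X)\subset C(\mathcal X)$.

Conversely, a nonzero section on $\mathcal X$ vanishes nowhere on $\Omega$, so its pullback to $X$ is nonzero. This completes the proof of Theorem B. ∎

**Corollary 5.3.** *For $X$ as in Theorem B, a character $\lambda$ of $L$ lies in $C(X)$ if and only if*
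$$\sum_{i\ge1}p^{-i}\langle\lambda,\sigma^{-i}\alpha^\vee\rangle\le0\qquad\text{for all }\alpha\in\Delta\setminus I .$$

*Proof.* The element $a_\alpha(t)$ acts on the line $V(\lambda)$ by $t^{\langle\lambda,\delta_\alpha\rangle}$. Necessity follows from Proposition 5.2, and sufficiency from the norm construction. ∎

## 6. Proof of Theorem A

We verify the hypotheses of Theorem B for each connected component of $X$. Such a component is smooth and projective of dimension $d$. We use the following known facts.

**(a)** The first de Rham cohomology of the universal abelian scheme extends to the toroidal compactification as the value of a logarithmic Dieudonné crystal. The Hodge tensors extend and define a $G$-torsor, which the Hodge filtration reduces to $P$ [MP, §§1.3 and 4.3]. The tensors are horizontal and Frobenius invariant ([Ki, §1.5]; [KM] for $p=2$).

**(b)** The resulting zip defines $\zeta:X\to\mathcal X$, and the pullback of $\mathcal V(\lambda)$ is the canonical extension of the automorphic bundle [GK2, Theorem 6.2.1]. On the interior, $\zeta$ is smooth [Zh]. So every component meets the open stratum.

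**(c)** A positive power of the Hodge line bundle has a Hasse invariant [KW].

**(d)** A positive power of the Hodge line bundle is the pullback of an ample bundle on the minimal compactification [MP, §5].

Facts (b)–(d) give hypothesis 2.

For hypothesis 1, let $R$ be the perfection of an affine étale chart of $X$. Give $W(R)$ the Teichmüller lift of the boundary log structure. Then $W(R)\to R$ is an exact divided power thickening with a Frobenius lift. Evaluating the crystal of (a) on it gives a projective $W(R)$-module with tensors, and a Frobenius that is bijective after inverting $p$.

Locally this module is a pullback of the extended de Rham bundle. Its tensors therefore define a $G$-torsor, with a reduction to $P$ modulo $p$. In an adapted trivialization, Frobenius is $b\varphi$ with $b\in G(W(R)[1/p])$.

In our convention, $\mu$ has weight $-1$ on the Hodge filtration and weight $0$ on a complement. Put $g=b\,\varphi(\mu(p))$. Over the interior, Dieudonné theory shows that $g$ and $g^{-1}$ are integral. The interior is dense and $R$ is reduced, so Teichmüller expansions show that they are integral everywhere. Thus $g\in G(W(R))$.

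A change of adapted trivialization by $x\in H(R)$ replaces $b$ by $xb\varphi(x)^{-1}$, and hence $g$ by $x\cdot g$. We obtain a display whose zip is $\zeta$. Theorem B now proves Theorem A. ∎

## 7. Proof of Theorem C

The datum in Theorem C has the adjoint datum of a PEL unitary Shimura variety over a real quadratic field. Here $p$ is inert in the real field, and the prime above it splits in the CM field.

A zip for this datum consists of rank three bundles $H_1,H_2$, subbundles $A_i\subset H_i$ of rank $i$ with quotients $B_i$, and exact sequences
$$0\to B_i^{(p)}\to H_{i+1}\to A_i^{(p)}\to0,\tag{6}$$
with indices taken modulo $2$. Let $\mathcal J\to\mathcal X$ classify splittings $H_i=A_i\oplus B_i$. It is a torsor under a vector bundle.

**The variety.** Let $X$ classify a point of $\mathcal J$, a line bundle $M$, and subbundle embeddings
$$M\otimes C\hookrightarrow\mathcal O^4\qquad\text{for each }C\in\{\mathcal O,A_1,A_2,B_1,B_2\}.$$
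Then $X$ is open in a projective bundle over $\mathcal J$. Its complement has codimension at least three in every fibre.

The embeddings define a map from $X$ to a product of Grassmannians. Over that product, $X$ parametrizes the exact sequences (6), so it is locally closed in a vector bundle. Hence $X$ is a smooth connected quasi-projective variety, and $X\to\mathcal X$ is smooth and surjective.

**Split zips have good reduction.** Let $K=k((t^{\mathbb R}))$ be the field of Hahn series, with valuation ring $O$. It is algebraically closed and spherically complete, with $|K^\times|=\mathbb R_{>0}$. We claim that every $K$-point of $\mathcal J$ extends to $O$.

Choose ultrametric norms on $A_1,A_2,B_1,B_2$, and give $H_i$ the maximum norm. By (6), the spaces $B_i^{(p)}$ and $A_i^{(p)}$ inherit subspace and quotient norms. Taking $p$-th roots gives new norms on $B_i$ and $A_i$.

This operation is $1/p$-Lipschitz for the complete metric $\sup_{x\neq0}\big|\log(|x|/|x|')\big|$ on tuples of norms. So it has a fixed point. Over $K$, every finite-dimensional normed space has an orthonormal basis adapted to a given subspace. The unit balls of the fixed point are therefore free $O$-modules on which (6) remains exact. This proves the claim.

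**Functions on flag strata.** The flag space of $X$ parametrizes full flags in $A_2$ and $B_1$. A closed flag stratum $Z$ is the reduced preimage of a closed substack of the stack of zips with flags.

Suppose a function $f$ on $Z$ is not locally constant. Then $|f(z)|>1$ for some $z\in Z(K)$. The split zip underlying $z$ extends to $O$, and so do its flags. Choosing new embeddings over $O$ gives a point $z'\in Z(O)$.

The points $z$ and $z'_K$ lie in the same fibre over the stack of split zips with flags. This fibre is open in a projective space, with complement of codimension at least three. So $f$ is constant on it, and $f(z)=f(z')\in O$. This is a contradiction. Thus $X$ satisfies all hypotheses of the abstract conjecture.

**An extra weight.** Put $a=A_1$ and $b=B_2^{-1}$. The sequences (6) give maps
$$u:H_1\to A_2^{(p)}\subset H_2^{(p)}\to a^{p^2},\qquad w:H_1^{(p)}\to B_1^{(p)}\to H_2\to b^{-1}.$$
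They also trivialize $(\det H_1)^{p^2-1}$. Restricting $u$ to $A_1$, and $w$ to $B_2^{(p^2)}$, gives sections
$$h_1\in H^0(\mathcal X,a^{p^2-1}),\qquad h_2\in H^0(\mathcal X,b^{p^2-1}).$$
On $\mathcal J$ we also have the projection $s:H_1\to a$. So $s^{(p)}\wedge u^{(p)}\wedge w$ is a section over $\mathcal J$ of the automorphic line bundle
$$\mathcal L=a^{p^3+p}\otimes b^{-1}\otimes(\det H_1)^{-p}.$$

Consider the following zips. Take $H_i=k^3$, $A_1=\langle e_1\rangle$ and $A_2=\langle e_1,e_2\rangle$. Use coordinate maps in (6), except that $B_1^{(p)}\to\langle e_2,e_3\rangle\subset H_2$ is given by a matrix $\rho\in\mathrm{GL}_2(k)$. Then $u=e_1^*$, so $h_1\ne0$.

- If $\rho=1$, then $w=e_3^*$ and $h_2\ne0$. For $s=e_1^*+e_2^*$ the wedge product is nonzero. Hence $H^0(X,\mathcal L)\ne0$.
- If $\rho$ exchanges $e_2$ and $e_3$, then $h_2=0$.

Suppose $\mathcal L^n$ has a nonzero section $f$ on $\mathcal X$, for some $n\geq1$. Since $E$ has a dense orbit, two nonzero sections of one line bundle on $\mathcal X$ are proportional. Therefore
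$$f^{p^2-1}h_2^n=c\,h_1^{n(p^3+p)}\qquad\text{with }c\in k^\times .$$
At the second zip above, the left side vanishes and the right side does not. So the weight of $\mathcal L$ lies in $C(X)\setminus C(\mathcal X)$. ∎
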